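\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defin}{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\ba}{\mathbf a}
\newcommand{\bg}{\mathbf g}
\newcommand{\bm}{\mathbf m}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\wt}{\widetilde}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\BMO}{\mathrm{BMO}^{-1}}
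\newcommand{\VMO}{\mathrm{VMO}^{-1}}
\newcommand{\with}{\quad\hbox{with}\quad}
\newcommand{\andf}{\quad\hbox{and}\quad}

\begin{document}
\title[Non-uniqueness from small data in $\mathrm{BMO}^{-1}$]
{Non-uniqueness for the density-dependent Navier--Stokes equations
with small data in $\mathrm{BMO}^{-1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the unforced inhomogeneous incompressible Navier--Stokes equations in $\R^3$ may have a continuum of solutions satisfying the energy inequality, even though the initial velocity and the initial momentum are arbitrarily small in $\mathrm{BMO}^{-1}$ and the initial density is continuous and arbitrarily close to $1$. To this end, we show that such small data can generate a prescribed large self-similar solution of the classical Navier--Stokes equations, together with its unstable directions. We apply this to the unstable solution found by T.~Hou, Y.~Wang and C.~Yang.
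\end{abstract}
\maketitle

\section*{Introduction}

This paper deals with the uniqueness of solutions to the inhomogeneous incompressible Navier--Stokes equations
\begin{equation}\label{INS}
\begin{cases}
\partial_t(\rho u)+\div(\rho u\otimes u)-\Delta u+\nabla P=0\qquad&\hbox{in }\ \R^3\times\R_+,\\
\partial_t\rho+\div(\rho u)=0&\hbox{in }\ \R^3\times\R_+,\\
\div u=0&\hbox{in }\ \R^3\times\R_+,
\end{cases}
\end{equation}
when the data $(\rho_0,u_0)$ are close to $(1,0)$ in scaling invariant norms. The unknowns are the density $\rho$, the velocity $u$ and the pressure $P$.
\smallbreak
For $\rho\equiv1$ one recovers the classical system
\begin{equation}\label{NS}
\partial_tu+\div(u\otimes u)-\Delta u+\nabla P=0,\qquad \div u=0 .
\end{equation}
It has global finite energy solutions (J.~Leray \cite{Leray}). Since the work of H.~Fujita and T.~Kato \cite{FK}, it has also been known to be globally well-posed for data that are small in suitable critical spaces. This line of results culminated in the theorem of H.~Koch and D.~Tataru \cite{KT}, in which smallness is measured by
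$$\|f\|_{\BMO}:=\sup_{x_0\in\R^3,\;r>0}\Bigl(\frac1{r^3}\int_0^{r^2}\!\!\int_{B(x_0,r)}|e^{t\Delta}f|^2\,dx\,dt\Bigr)^{\frac12}.$$
The two theories agree: for data that are small in $\BMO$ and slightly better than $L^2$, every Leray solution is the Koch--Tataru solution (see \cite{Barker,Chemin}).
\medbreak
Finite energy solutions of \eqref{INS} exist globally as well (see the book by P.-L.~Lions \cite{Lions}). Starting with \cite{D03}, much work has gone into extending the critical theory to \eqref{INS}. The critical norm for the density is that of $L^\infty$, and the results that come closest to \cite{KT} are the following.
\begin{itemize}
\item R.~Danchin and I.~Vasilyev \cite{DV} used tent spaces to get global solutions when $\rho_0-1$ is small in $L^\infty$ and $u_0$ is small in a subspace $U_\alpha$ of $\BMO$. They raised the question of data that are only in $\BMO$, and pointed out the difficulty of uniqueness for rough densities.
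\item T.~Hao, F.~Shao, D.~Wei, P.~Zhang and Z.~Zhang \cite{HSWZZ} put the smallness on the momentum $\PP(\rho_0u_0)$, where $\PP$ is the Leray projector. They proved global existence and weak-strong uniqueness when it is small in $\dot B^{-1+3/p}_{p,\infty}$, $3<p<\infty$, and $\rho_0-1$ is small in $L^\infty$. They observed that their proof of uniqueness does not reach $\BMO$.
\item R.~Hu, Q.-H.~Nguyen, F.~Shao, D.~Wei, P.~Zhang and Z.~Zhang \cite{HNSWZZ} solved \eqref{INS} locally for $u_0\in L^2\cap\VMO$ and $\rho_0\in C^1$, and globally for small data with $\rho_0\in C^2$. They left uniqueness open, noting that weak-strong uniqueness can be obtained if in addition $u_0\in L^q$ for some $q>2$.
\end{itemize}
These results suggest that \eqref{INS} should be well-posed for small data in $L^\infty\times\BMO$. We show that it is not. Uniqueness fails among solutions that satisfy the energy inequality and are Lipschitz for small positive times. This happens with a continuous density, and with a velocity and a momentum that both belong to $L^q\cap\VMO$ for some $q>2$.
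\medbreak
Our proof builds on the program of H.~Jia and V.~\v Sver\'ak \cite{JS}, in which non-uniqueness comes from the instability of a self-similar solution. That program was carried out with a force by D.~Albritton, E.~Bru\'e and M.~Colombo \cite{ABC}, and without force by T.~Hou, Y.~Wang and C.~Yang \cite{HWY}. Another unstable profile is given in \cite{CIJP}, and a different construction in \cite{HQSZ}. The self-similar data of \cite{CIJP,HWY} are large in $\BMO$, and so are the data for which M.~Coiculescu and S.~Palasek \cite{CP} found two smooth solutions of \eqref{NS}. For \eqref{INS}, non-uniqueness was obtained in \cite{Li} in a much weaker class than ours, with densities in $L^p$ for $p$ close to $1$. The new point of the present paper is that a nearly constant density can turn \emph{small} critical data into a \emph{prescribed large} self-similar flow, accurately enough for the instability to survive.

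\section{The main result}

We denote by $\VMO$ the closure of $C_c^\infty(\R^3)$ in $\BMO$. For vectors $A,B$ and a matrix field $F$, we set
$$A\odot B:=A\otimes B+B\otimes A,\qquad A\wedge B:=A\otimes B-B\otimes A,\qquad(\div F)_i:=\sum_j\partial_jF_{ij}.$$

\begin{defin}
Let $\rho_0$ be bounded and bounded away from zero, and let $u_0\in L^2$ be divergence-free. A \emph{Lions solution} is a distributional solution of \eqref{INS} on $\R^3\times\R_+$ with data $(\rho_0,u_0)$, such that $\inf\rho_0\le\rho\le\sup\rho_0$ and, for almost every $t>0$,
$$\frac12\|\sqrt{\rho(t)}\,u(t)\|_{L^2}^2+\int_0^t\|\nabla u\|_{L^2}^2\,ds\le\frac12\|\sqrt{\rho_0}\,u_0\|_{L^2}^2 .$$
\end{defin}

Here is our main result.

\begin{theorem}\label{main}
Let $\varepsilon>0$ and $\alpha\in(0,1/2)$. There exist $T>0$, a density $\rho_0$ and a divergence-free velocity $u_0$, with $\rho_0-1$ and $u_0$ compactly supported, such that:
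\begin{enumerate}
\item[(i)] $\|\rho_0-1\|_{L^\infty}\le\varepsilon$, and $|\rho_0(x)-\rho_0(y)|\le\varepsilon\bigl|\log|x-y|\bigr|^{-\alpha}$ for $|x-y|\le1/2$;
\item[(ii)] $u_0$ and $\rho_0u_0$ belong to $\VMO$, and
$$\|u_0\|_{\BMO}+\|\rho_0u_0\|_{\BMO}+\|u_0\|_{L^2\cap L^{9/4}}\le\varepsilon;$$
\item[(iii)] System \eqref{INS} has a continuum of Lions solutions with data $(\rho_0,u_0)$, which are pairwise distinct on $(0,T]$.
\end{enumerate}
These solutions satisfy $\|u(t)\|_{L^\infty}\le Ct^{-1/2}|\log t|^{1/2}$ on $(0,T]$. Moreover, for some $p>10$ and all $s\in(0,T)$, we have $\nabla u\in L^\infty(\R^3\times(s,T))$ and $\partial_tu,\nabla^2u\in L^p(\R^3\times(s,T))$.
\end{theorem}

Since $\PP$ is bounded on $\BMO$, the quantity $\PP(\rho_0u_0)$ is small too. Besides classical facts, the proof uses the following result, see \cite[Theorem 2]{HWY} and the regularity statement that follows it.

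\begin{thmA}[Hou--Wang--Yang]
There exist a divergence-free field $U_0$, homogeneous of degree $-1$ and smooth away from the origin, and a smooth field $\bar U$ with
\begin{equation}\label{profile}
\bar U-U_0\in\bigcap_{m\ge0}H^m(\{|x|>1\})\andf \bar U(x)-U_0(x)=O(|x|^{-2})\ \hbox{ at infinity},
\end{equation}
such that $U(x,t):=t^{-1/2}\bar U(x/\sqrt t)$ solves \eqref{NS}. Furthermore, there exist $\lambda>0$ and a nonzero divergence-free $\phi\in H^1$ such that $t^{\lambda-1/2}\phi(x/\sqrt t)$ solves
\begin{equation}\label{LNS}
\partial_tz-\Delta z+\PP\div(U\odot z)=0 .
\end{equation}
\end{thmA}

\begin{rem}
The proof of Theorem A is computer-assisted. Ours is not, and it uses no feature of $U$ other than those just stated. For \emph{any} self-similar solution satisfying \eqref{profile}, stable or not, it gives data as in (i)--(ii), an exponent $\eta>0$, a path $\xi$ and a Lions solution such that
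$$u(x,t)=\xi'(t)+U(x-\xi(t),t)+O(t^{\eta-1/2})\quad\hbox{for }\ |x|\le t^{1/2-\eta},\quad t\to0 .$$
Theorem \ref{main} says nothing about $C^1$ densities, and we do not know whether the bound $\alpha<1/2$ is optimal.
\end{rem}

The proof rests on three observations.
\begin{enumerate}
\item[1.] A small shear wave of frequency $N$ resonates with density layers of the same frequency and of amplitude $\delta$. This creates a weak mean flow that lasts for a time $N^{-2}$. The pressure adds up the contributions of about $\log N$ dyadic shells. The outcome is an almost uniform velocity of size $KN$ with $K\gg1$, which we call a \emph{pulse}.
\item[2.] The pulse shakes the layers and excites a second wave, of size $\delta KN$. The interaction of the two waves leaves behind a low frequency velocity that depends linearly on the first one. If $\delta K\gg1$, we can make it equal to a given piece of $U_0$.
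\item[3.] Near the origin, a pulse is just a translation. Elsewhere it amplifies errors, but only by a factor $N^{o(1)}$ if $K^2\ll\log N$. The errors in our construction are negative powers of $N$.
\end{enumerate}
The constraints $\delta K\gg1$ and $K^2\ll\log N$ account for the exponent $1/2$ in (i). The creation of low frequencies by high frequency interactions is at the heart of \cite{BP} and \cite{CP}. The use of maximal regularity in the equation for $\PP(\rho u)$ is borrowed from \cite{HSWZZ}, and the multi-scale expansions are of the type used in reiterated homogenization \cite{BLP}.

The first two points are the subject of Section \ref{s:data}, and the third one of Section \ref{s:key}. Theorem \ref{main} is proved in Section \ref{s:proof}. Three linear lemmas are proved in the Appendix.
\medbreak
We write $A\lesssim B$ for $A\le CB$, and $\|\cdot\|_q$ for the norm of $L^q(\R^3)$. We set
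\begin{equation}\label{MB}
\cM f(t):=\PP f(t)+\int_0^t\Delta e^{(t-s)\Delta}\PP f(s)\,ds,\qquad
\cB F(t):=\int_0^te^{(t-s)\Delta}\PP\div F(s)\,ds .
\end{equation}
With $a:=\rho-1$, the momentum equation then reads
\begin{equation}\label{mild}
u=e^{t\Delta}\PP(\rho_0u_0)-\cM(au)-\cB(\rho u\otimes u).
\end{equation}

\section{The construction of the data}\label{s:data}

We build one pulse for each integer $k\ge k_0$, where $k_0$ is large. In this section, constants are independent of $k$ and $k_0$.

\subsection{Scales and cut-off functions}

Fix $\theta\in(0,1/20]$ such that $\frac12-\frac{3\theta}2>\alpha$. Set $b:=1.01$ and
$$\Lambda_k:=b^k,\qquad N_k:=e^{\Lambda_k},\qquad\delta_k:=\Lambda_k^{-\frac12+\frac{3\theta}2},\qquad K_k:=\Lambda_k^{\frac12-\frac\theta2}.$$
Then
\begin{equation}\label{param}
\delta_kK_k=\Lambda_k^\theta,\quad\delta_k^2\Lambda_k=\Lambda_k^{3\theta},\quad\frac{K_k}{\delta_k\Lambda_k}=\Lambda_k^{-2\theta},\quad
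\Lambda_k^2\frac{N_{j-1}}{N_j}\lesssim N_k^{-\frac1{200}}\ \hbox{ if }\ j\ge k-8 .
\end{equation}
Let $\varsigma(x):=\log_b\log(1/|x|)$ for $|x|<1$, so that $\varsigma(x)=k$ means $|x|=1/N_k$. Choose smooth functions $\varphi,h,\chi,\wt\chi:\R\to[0,1]$ such that:
\begin{itemize}
\item $\varphi$ is supported in $(-6,-2)$ and $\sum_{n\in\mathbb Z}\varphi(\cdot-3n)=1$;
\item $h=0$ on $(-\infty,-7]$ and $h=1$ on $[-6,\infty)$;
\item $\chi$ is supported in $(-8,-1)$ and equals $1$ on $[-7,-2]$;
\item $\wt\chi$ is supported in $(-16,0)$ and equals $1$ on $[-15,-1]$.
\end{itemize}
Put $\varphi_k:=\varphi(\varsigma-k)$, extended by zero for $|x|\ge1$, and define $h_k,\chi_k,\wt\chi_k$ likewise. The derivatives of order $m\ge1$ of these functions are $O(\Lambda_k^{-1}|x|^{-m})$. We set
$$A_k:=\{N_{k-1}^{-1}\le|x|\le N_{k-8}^{-1}\},\qquad\Omega_k:=\{N_{k-1}^{-1}\le|x|\le N_{k-15}^{-1}\},$$
and $\cI_k:=\{j\ge k_0:\ k-7\le j\le k\}$. Thus $\operatorname{supp}\chi_j\subset A_j\subset\Omega_k$ for $j\in\cI_k$.

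The canonical basis $(e_i)$ of $\R^3$ and the coordinates $x_i$ are indexed modulo $3$. The $k$-th family of density layers is
$$a_k^0(x):=\delta_k\chi_k(x)\cos(N_kx_k).$$
Next, we cut $U_0$ into pieces. Since $U_0$ is divergence-free and homogeneous of degree $-1$, we have $U_0=\div(U_0\wedge x)$. Write $U_0\wedge x=\sum_{i=1}^3\psi_i\,e_{i+1}\wedge e_{i+2}$, where the $\psi_i$ are homogeneous of degree $0$ and indexed modulo $3$. Set
\begin{equation}\label{Psi}
\Psi_k:=\varphi_k\psi_k\,e_{k+1}\wedge e_{k+2}\andf U_{\rm out}:=U_0-\sum_{k\ge k_0}\div\Psi_k .
\end{equation}
The field $U_{\rm out}$ is smooth and divergence-free. It vanishes near the origin and equals $U_0$ for $|x|\ge1$. The task of the $k$-th pulse is to create $\div\Psi_k$.

\subsection{The cell problem}

We fix $k$, and drop this index from $N,\Lambda,\delta,K$. Let
$$r(x):=(|x|^2+N_{k-1}^{-2})^{1/2}\andf\omega_k(x):=(1+N_{k-8}|x|)^{-1}.$$
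For functions tending to $0$ at infinity, we define
$$|f|_0:=\sup_{x\in\R^3}\omega_k(x)^{-1}\bigl\|f(x+r(x)\,\cdot)\bigr\|_{H^{10}(B(0,1/2))}\andf|f|_1:=|r\nabla f|_0 .$$
Note that $|fg|_0\lesssim|f|_0|g|_0$ and that $|\nabla^mf|\lesssim|f|_0\,r^{-m}\omega_k$ for $m\le8$. The following lemma is proved in the Appendix.

\begin{lemma}\label{l:leray}
We have $|f|_0\lesssim\Lambda|f|_1$ and $|\PP f|_1\lesssim|f|_1$, as well as $|\chi_jf|_i\lesssim|f|_i$ for $i=0,1$ and $j\in\cI_k$.

Let $\psi$ be homogeneous of degree $0$ and smooth away from the origin. Let $g$ be radial and supported in $A_k$, with $|\nabla^mg|\le C_m|x|^{-m}$ for all $m\ge0$. Then, for any unit vector $e$,
\begin{equation}\label{log}
\Bigl|\PP(g\psi e)-\Bigl(\int_{|x|}^\infty g(s)\frac{ds}s\Bigr)M_\psi e\Bigr|_0\lesssim1\with
M_\psi:=\frac1{4\pi}\int_{S^2}(3\sigma\otimes\sigma-\Id)\psi\,d\sigma .
\end{equation}
\end{lemma}

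If $\psi(\sigma)=Q\sigma\cdot\sigma$ with $Q$ symmetric and traceless, then $M_\psi=\frac25Q$. Hence we may choose $\psi_k'$ and $\psi_k''$, depending only on $k$ modulo $3$, such that
$$M_{\psi_k'}e_{k+1}=-M_{\psi_k}e_{k+2}\andf M_{\psi_k''}e_{k+1}=-e_{k+1}.$$
The amplitude of the $k$-th shear wave is
\begin{equation}\label{c}
c:=-8\Lambda^{-\theta}\varphi_k\,(\psi_ke_{k+2}+\psi_k'e_{k+1})-\frac{2K}\delta(x\cdot\nabla h_k)\,\psi_k''e_{k+1}.
\end{equation}
It is orthogonal to $e_k$, and $\chi_k=1$ on its support. By \eqref{param} and \eqref{log},
\begin{equation}\label{Pc}
|c|_0+|c|_1\lesssim\Lambda^{-\theta}\andf\Bigl|\frac\delta2\PP c+Kh_ke_{k+1}\Bigr|_0\lesssim\delta .
\end{equation}

We call \emph{profile} a function $f(x,y,\tau)$ of $x\in\R^3$, $y=(y_j)_{j\in\cI_k}$ and $\tau\ge0$, which is $2\pi$-periodic in each $y_j$ and does not depend on $y_j$ when $x\notin A_j$. Denoting by $f_n$ its Fourier coefficients in $y$, we set
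$$\|f\|_{(i)}:=\sum_n(1+|n|)^{10}\sup_{\tau\ge0}e^{\tau/2}|f_n(\cdot,\tau)|_i,\qquad i=0,1 .$$
Let $E_j$ be the average over all the $y_i$ with $i>j$, let $D_j:=E_j-E_{j-1}$, and let $\bar f$ be the average over $y$. Then $f=\bar f+\sum_{j\in\cI_k}D_jf$, and $D_jf$ is supported in $A_j$. The phase $y_j$ will oscillate in the direction $e_j$, much faster than the previous ones. The Leray projector should therefore act on profiles as
$$\PP^\sharp f:=\PP\bar f+\sum_{j\in\cI_k}(\Id-e_j\otimes e_j)D_jf .$$
Let $\ba:=\sum_{j\in\cI_k}\delta_j\chi_j\cos y_j$. We look for a profile $\bu=\PP^\sharp\bu$ such that, with $\bm:=(1+\ba)\bu$ and $\bg:=\PP^\sharp\bm$,
\begin{equation}\label{cell}
\partial_\tau\bg=\partial_{y_k}^2\bu,\qquad\bg|_{\tau=0}=c\cos y_k .
\end{equation}
Any solution satisfies $\bg=D_k\bg$. Consequently,
\begin{equation}\label{geom}
\begin{gathered}
\div\bar\bu=0,\qquad\PP\bar\bm=0,\qquad D_j\bu\perp e_j\ \hbox{ for all }j,\\
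D_j\bm\parallel e_j\ \hbox{ for }j<k,\qquad D_k\bm-\bg\parallel e_k .
\end{gathered}
\end{equation}

\begin{lemma}\label{l:cell}
If $k_0$ is large enough, then \eqref{cell} has a solution such that
\begin{gather}
\|\bu\|_{(0)}\lesssim K,\quad|\partial_\tau\bu|\lesssim\Lambda e^{-\tau/2},\quad\|\bar\bm\|_{(1)}\lesssim\delta,\quad\|\bar\bm-\bar\bu\|_{(0)}\lesssim\delta\Lambda^{3\theta},\label{cell1}\\
\|D_j\bm\otimes D_j\bu\|_{(0)}\lesssim\Lambda^{-2\theta}\quad\hbox{for }\ j<k,\label{cell2}\\
\int_0^\infty E_{k-1}(D_k\bm\otimes D_k\bu)\,d\tau=-\Psi_k+O(\Lambda^{-2\theta}).\label{cell3}
\end{gather}
\end{lemma}

\begin{proof}
It suffices to solve $\bu=\bu_0-\cT\bu$, where $\bu_0:=e^{-\tau}c\cos y_k$ and
$$\cT f:=\mathcal R\PP^\sharp(\ba f)\with\mathcal Rf(\tau):=f(\tau)+\int_0^\tau\partial_{y_k}^2e^{(\tau-s)\partial_{y_k}^2}f(s)\,ds .$$
The operator $\mathcal R$ has norm at most $3$ for both norms. Hence Lemma \ref{l:leray} gives
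\begin{equation}\label{T}
\|\cT f\|_{(1)}\lesssim\delta\|f\|_{(1)}\andf\|\cT f-\overline{\cT f}\|_{(0)}\lesssim\delta\|f\|_{(0)} .
\end{equation}
So $\bu:=\sum_{n\ge0}(-\cT)^n\bu_0$ is a solution, and $\|\bu-\bu_0\|_{(1)}\lesssim\delta$. As $\bar\bu_0=0$, this gives the bound on $\bar\bm$. The bound on $\partial_\tau\bu$ follows in the same way from $(\Id+\PP^\sharp\ba)\partial_\tau\bu=\partial_{y_k}^2\bu$, using the weight $(1+|n|)^8$.

Let $\bv:=Kh_ke^{-\tau}e_{k+1}$. Since $\overline{\cT\bu_0}=\frac\delta2e^{-\tau}\PP c$, we infer from \eqref{Pc} and \eqref{T} that $\|\cT\bu_0+\bv\|_{(0)}\lesssim\delta$. The terms with $n\ge2$ contribute $O(\Lambda\delta^2)$ to the norm $\|\cdot\|_{(0)}$. Therefore
$$\|\bu-\bv\|_{(0)}\lesssim\Lambda^{3\theta}.$$
As $\ba\bv$ has zero average, this completes the proof of \eqref{cell1}.

Using \eqref{T} again, we get, up to errors $O(\delta\Lambda^{3\theta})$ in the norm $\|\cdot\|_{(0)}$,
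$$\bu-\bar\bu\approx\bu_0-\cT\bv\andf\bm-\bar\bm\approx\bu_0-\cT\bv+\ba\bv .$$
The right-hand sides are $O(\Lambda^\theta)$. In a product, the errors thus contribute $O(\delta\Lambda^{4\theta})$, which is $O(\Lambda^{-2\theta})$.

For $j<k$, we find
$$D_j\bu\approx-\delta_j\chi_j\cos y_j\,(\Id-e_j\otimes e_j)\bv\andf D_j\bm\approx\delta_j\chi_j\cos y_j\,(e_j\otimes e_j)\bv .$$
As $\bv$ is parallel to a coordinate axis, one of these two expressions is zero. This proves \eqref{cell2}.

For $j=k$, set $c':=\Lambda^\theta\chi_kh_ke_{k+1}$. Since $\mathcal R(e^{-\tau}\cos y_k)=(1-\tau)e^{-\tau}\cos y_k$, we find
$$D_k\bu\approx e^{-\tau}\bigl(c+(\tau-1)c'\bigr)\cos y_k\andf D_k\bm\approx e^{-\tau}(c+\tau c')\cos y_k .$$
Now, the large term $c'\otimes c'$ cancels out in the time integral:
$$\frac12\int_0^\infty e^{-2\tau}(c+\tau c')\otimes\bigl(c+(\tau-1)c'\bigr)\,d\tau=\frac14c\otimes c+\frac18c'\wedge c .$$
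By \eqref{c}, we have $\frac18c'\wedge c=-\Psi_k$ and $c\otimes c=O(\Lambda^{-2\theta})$, whence \eqref{cell3}.
\end{proof}

\subsection{The pulses}

By \eqref{geom}, $\bu\cdot e_k$ does not depend on $y_k$. We may thus associate to any profile $f$ the function $f^\flat(x,t):=f(x,Y(x,t),N^2t)$, where
$$Y_j:=N_jx_j\ \hbox{ for }j<k\andf Y_k:=Nx_k-\int_0^{N^2t}(\bu\cdot e_k)\bigl(x,(Y_j)_{j<k},s\bigr)\,ds .$$
We have
\begin{equation}\label{dt}
\partial_tf^\flat=N^2\bigl(\partial_\tau f-(\bu\cdot e_k)\partial_{y_k}f\bigr)^\flat .
\end{equation}
Errors will be measured by
$$\cE_k(x,t):=N^{-\frac1{200}}e^{-N^2t/2}\omega_k(x).$$
Observe that $\nabla Y_k=Ne_k+O(KN_{k-1})$, that $1/r\le N_{k-1}$ on $\R^3$, and that $1/r\le N_{j-1}$ on $A_j$. In view of \eqref{param}, if $\|f\|_{(0)}\lesssim\Lambda$ and if either $j=k$ or $f=D_jf$, then
\begin{equation}\label{dx}
N_j^{-1}\nabla f^\flat=(\partial_{y_j}f)^\flat e_j+O(\cE_k).
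\end{equation}

\begin{lemma}\label{l:twoscale}
Let $f=D_jf$ with $\|f\|_{(0)}\lesssim\Lambda$. The following holds, with remainders supported in $A_j$.
\begin{enumerate}
\item If $f$ is a vector parallel to $e_j$, then $f^\flat$ is a gradient up to $O(\cE_k)$.
\item If $f$ is a vector orthogonal to $e_j$, then $f^\flat$ is divergence-free up to $O(\cE_k)$.
\item If $f$ is a matrix and $fe_j\parallel e_j$, then $\PP\div f^\flat=\PP\div F$ with $F=O(\cE_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\wt f$ be the primitive of $f$ in $y_j$ with zero average. For the first two items, apply \eqref{dx} to $N_j^{-1}\nabla(\wt f\cdot e_j)^\flat$ and to $N_j^{-1}\div(\wt f\wedge e_j)^\flat$. For the third one, apply the second item to the rows of $f-(fe_j\cdot e_j)\Id$.
\end{proof}

The $k$-th pulse is the velocity $V_k:=N\bu^\flat$, together with the density fluctuation $\wt a_k:=\ba^\flat$. Note that $\wt a_k$ is supported in $\Omega_k$, and equals $\sum_{j\in\cI_k}a_j^0$ at time $0$. From \eqref{cell1}, \eqref{dt} and \eqref{dx}, we get
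\begin{equation}\label{V}
\begin{gathered}
|V_k|\lesssim KNe^{-N^2t/2}\omega_k,\qquad|\nabla^2V_k|+|\partial_tV_k|\lesssim\Lambda N^3e^{-N^2t/2},\\
|\nabla V_k|\lesssim N^2e^{-N^2t/2}\bigl(K\mathbf 1_{A_k}+N^{-\frac1{200}}\bigr),
\end{gathered}
\end{equation}
and
\begin{equation}\label{at}
|\nabla\wt a_k|\lesssim N,\qquad|\partial_t\wt a_k+V_k\cdot\nabla\wt a_k|\lesssim N^2\cE_k .
\end{equation}
Using the bound on $\nabla V_k$ if $|x|<1/N_{k-1}$, and the bound on $V_k$ otherwise, we also get
\begin{equation}\label{Vflat}
|V_k(x,t)-V_k(0,t)|\lesssim N^{2-\frac1{200}}e^{-N^2t/2}|x| .
\end{equation}
The next statement says that a small momentum $\mu_k$ produces the pulse and leaves $\div\Psi_k$ behind.

\begin{prop}\label{p:pulse}
We have
\begin{equation}\label{pulse}
V_k=e^{t\Delta}(\PP\mu_k-\div\Psi_k)-\cM(\wt a_kV_k+Z_k)-\cB\bigl((1+\wt a_k)V_k\otimes V_k+F_k\bigr)+(\Id-\PP)Z_k'
\end{equation}
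with $|Z_k|+|Z_k'|\lesssim N\cE_k$ and $|F_k|\lesssim N^2\cE_k$. Here $\mu_k=\div G_k+f_k$, where $G_k$ and $f_k$ are continuous and supported in $\Omega_k$, and
$$|G_k|\lesssim\Lambda^{-\theta},\qquad|f_k|\lesssim\Lambda^{-\frac12}|x|^{-1},\qquad|\nabla^m\mu_k|\lesssim N^{1+m}\ \hbox{ for }\ m\le4 .$$
\end{prop}

\begin{proof}
Let $\wt\bg$ be the primitive of $\bg$ in $y_k$ with zero average. Set
$$\mathbf W(\tau):=\int_\tau^\infty E_{k-1}(\bm\otimes\bu)\,ds\andf\mathsf M:=\PP\div(\wt\bg\otimes e_k+\mathbf W)^\flat .$$
These profiles have norm $\|\cdot\|_{(0)}\lesssim K^2\le\Lambda$. By \eqref{dx}, we have $\mathsf M=\PP(N\bg^\flat+O(N\cE_k))$. Hence \eqref{geom} and Lemma \ref{l:twoscale} give
\begin{equation}\label{M1}
\mathsf M=\PP\bigl((1+\wt a_k)V_k+Z_k\bigr)\andf(\Id-\PP)V_k=(\Id-\PP)Z_k' .
\end{equation}
Next, \eqref{cell} and \eqref{dt} yield
$$\partial_t\mathsf M+\PP\div\bigl((1+\wt a_k)V_k\otimes V_k\bigr)=N^2\PP\div\bigl(\partial_{y_k}\bu\otimes e_k+\mathbf D\bigr)^\flat$$
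with $\mathbf D:=D_k(\bm\otimes\bu)-(\bu\cdot e_k)\bg\otimes e_k$. Since $\mathbf De_k=(\bu\cdot e_k)(D_k\bm-\bg)$ is parallel to $e_k$, Lemma \ref{l:twoscale} applies to $\mathbf D$. By \eqref{dx}, $N^2(\partial_{y_k}\bu\otimes e_k)^\flat$ is the Jacobian matrix of $V_k$ up to $O(N^2\cE_k)$. Therefore
$$\partial_t\mathsf M-\Delta\PP V_k+\PP\div\bigl((1+\wt a_k)V_k\otimes V_k+F_k\bigr)=0 .$$
Together with \eqref{M1}, this is \eqref{pulse} with initial term
$$\mathsf M(0)=\PP\div\bigl(\sin(Nx_k)\,c\otimes e_k+\mathbf W^\flat(\cdot,0)\bigr).$$

To compute it, we expand
\begin{align*}
E_{k-1}(\bm\otimes\bu)={}&E_{k-1}(D_k\bm\otimes D_k\bu)+\sum_{j<k}D_j\bm\otimes D_j\bu\\
&+\sum_{j<k}\bigl(D_j\bm\otimes E_{j-1}\bu+E_{j-1}\bm\otimes D_j\bu\bigr)+\bar\bm\otimes\bar\bu .
\end{align*}
By \eqref{cell2} and \eqref{cell3}, the time integral of the first line is $-\Psi_k+O(\Lambda^{-2\theta})$, and it is supported in $\Omega_k$. By \eqref{geom}, the last item of Lemma \ref{l:twoscale} applies to each term of the sum in the second line. Finally, since $\bar\bm$ is a gradient and $\div\bar\bu=0$,
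$$\PP\div(\bar\bm\otimes\bar\bu)=\PP\bigl((\bar\bu-\bar\bm)\cdot\nabla\bar\bm\bigr).$$
We let $f_k$ be the time integral of $(\bar\bu-\bar\bm)\cdot\nabla\bar\bm$. It is supported in $\Omega_k$, and \eqref{cell1} gives $|x||f_k|\lesssim\delta^2\Lambda^{3\theta}\le\Lambda^{-1/2}$. We let $G_k$ be the sum of $\sin(Nx_k)\,c\otimes e_k$ and of the remainders above. Then $\mathsf M(0)=\PP\mu_k-\div\Psi_k$.

Those remainders, as well as $f_k$, are built from profiles of size $O(\Lambda)$ that do not depend on $y_k$. Each derivative falling on them costs at most $N_{k-1}$, which gives the bounds on $\nabla^m\mu_k$.
\end{proof}

\subsection{The initial density and velocity}

We want the initial momentum to be essentially $\sum_k\mu_k$. With the density $1+\sum_ka_k^0$, the corresponding velocity would contain $\sum_kV_k(\cdot,0)$, which is not small. To avoid this, we add much finer and weaker layers. Set
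$$\rho_0:=1+\sum_{k\ge k_0}a_k^0+a_0'\with a_0':=\sum_{k\ge k_0}N_k^{-\frac1{10}}\wt\chi_k\sum_{i=1}^3\cos(N_k^3x_i),$$
$$u_0:=\sum_{k\ge k_0}u_{0,k}\with u_{0,k}:=2N_k^{\frac1{10}-3}\sum_{i=1}^3\div\bigl((\mu_k\cdot e_i)\sin(N_k^3x_{i+1})\,e_i\wedge e_{i+1}\bigr).$$

\begin{prop}\label{p:data}
If $k_0$ is large enough, then $(\rho_0,u_0)$ satisfies items {\rm(i)} and {\rm(ii)} of Theorem \ref{main}. Moreover,
\begin{equation}\label{nu}
\rho_0u_{0,k}=\mu_k+\nu_k\with|\nu_k|\lesssim N_k^2\andf\nu_k=\div O(N_k^{-1})+O(1),
\end{equation}
where the two remainders are continuous and supported in $\Omega_k$.
\end{prop}

\begin{proof}
The $k$-th term of $\rho_0-1$ is $O(\delta_k)$. For $|x-y|\le1/2$, its increments are bounded by
$$C\delta_k\min(1,N_k^3|x-y|)\lesssim\delta_k\Lambda_k^\alpha\bigl|\log|x-y|\bigr|^{-\alpha}.$$
Since $\sum_k\delta_k\Lambda_k^\alpha<\infty$, we get (i).

The field $u_{0,k}$ is divergence-free and supported in $\Omega_k$, and
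$$u_{0,k}=2N_k^{\frac1{10}}\sum_{i=1}^3(\mu_k\cdot e_i)\cos(N_k^3x_{i+1})\,e_i+O(1).$$
Multiply the main term by $\rho_0$ and expand the cosines. Only a bounded number of terms of $\rho_0$ meet $\Omega_k$. Their frequencies are $0$, or $N_j\le N_{k+7}$, or $N_j^3$. So the only resonant products are the $\cos^2(N_k^3x_{i+1})$, and their averages add up to $\mu_k$. Each remaining term has the form $ge^{i\zeta\cdot x}$ with $|\zeta|\ge N_k^3/2$ and $N_k|g|+|\nabla g|\lesssim N_k^{21/10}$. One integration by parts gives \eqref{nu}.

We have $|u_{0,k}|\lesssim N_k^{11/10}$ and $|\Omega_k|\lesssim N_{k-15}^{-3}\le N_k^{-5/2}$. Hence the series defining $u_0$ converges in $L^2\cap L^{9/4}$, and its sum is small. The sets $\Omega_k$ have bounded overlap, and $\|f_k\|_3^3\lesssim\Lambda_k^{-1/2}$. So both $u_0$ and $\rho_0u_0$ have the form $\div G+f$, where $G$ is continuous and compactly supported, and $\|G\|_\infty+\|f\|_3\to0$ as $k_0\to\infty$. As $\div L^\infty$ and $L^3$ are continuously embedded in $\BMO$ (see \cite{KT}), we get (ii).
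\end{proof}

\section{The key inequality}\label{s:key}

\subsection{The linearized flow}

By \eqref{profile} and interpolation, there is a constant $C_U\ge1$ such that
$$|U|+\sqrt t\,|\nabla U|\le C_U(\sqrt t+|x|)^{-1}\andf|\nabla^2U|+|\partial_tU|\le C_Ut^{-3/2}.$$
We set $\kappa:=\bigl(500(6C_U+3)\bigr)^{-1}$. Recall that the kernel of $e^{t\Delta}\PP\div$ is $O((\sqrt t+|x|)^{-4})$, and that
\begin{equation}\label{conv}
\int_{\R^3}\frac{dy}{(\sqrt{t-s}+|x-y|)^4(\sqrt s+|y|)^m}\lesssim\frac1{\sqrt{t-s}\,(\sqrt t+|x|)^m},\qquad m=1,2,\quad 0<s<t .
\end{equation}
Let $X$ be the space of continuous divergence-free fields with $\|f\|_X:=\sup\,(1+|x|)|f(x)|<\infty$. For $f\in X$, let $z$ be the mild solution of \eqref{LNS} with $z(\cdot,1)=f$, and set $Sf:=\sqrt2\,z(\sqrt2\,\cdot,2)$. The following consequence of Theorem A is proved in the Appendix.

\begin{lemma}\label{l:spec}
There exists $\eta\in(0,\kappa/5]$ such that $\cS:=2^{-\eta}S$ has no spectrum on the unit circle. Let $\Pi$ be its spectral projector for the exterior of that circle. The range $X_u$ of $\Pi$ is nonzero, finite dimensional, and contained in $H^m$ for all $m$. If a bounded sequence $(f_n)$ of $X$ converges pointwise to $f\in X$, then $\Pi f_n\to\Pi f$.
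\end{lemma}

We fix such an $\eta$, and set
$$p:=100/\eta\andf\beta:=\tfrac12-1.7\,\eta .$$
We then fix $k_0$ so large that Section \ref{s:data} applies, and that $\sum_{k\ge k_0}\delta_k$ is small compared with the maximal regularity constants used below. These depend only on $\eta$. From now on, implicit constants may depend on $\eta$ and $k_0$.

\subsection{The regularized problems}

Let $n\ge k_0$. We solve \eqref{INS} from an initial time $t_*\in(0,N_n^{-6}]$, which will be small in terms of $n$. The initial density $\rho_*=1+a_*$ is obtained by keeping only the terms with $k\le n$ in $\rho_0$. Given $\zeta\in X_u$ with $\|\zeta\|_X\le1$, we set
$$z_*:=t_*^{\eta-\frac12}\zeta(\cdot/\sqrt{t_*}),\qquad v_*:=U(t_*)+z_*,$$
and we define the divergence-free initial velocity $u_*$ by
\begin{equation}\label{mstar}
\PP(\rho_*u_*)=m_*:=v_*-U_{\rm out}+\sum_{k_0\le k\le n}\bigl(\PP(\rho_0u_{0,k})-\div\Psi_k\bigr).
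\end{equation}
This makes sense since $\Id+\PP a_*$ is invertible on the divergence-free fields of $L^2$ and of $L^p$. As $a_*$ is smooth, it is also invertible on the corresponding Sobolev spaces, with constants depending on $n$. In particular $u_*\in H^4$. By \eqref{Psi},
\begin{equation}\label{mconv}
m_*=(U(t_*)-U_0)+z_*+\sum_{k>n}\div\Psi_k+\sum_{k\le n}\PP(\rho_0u_{0,k})\longrightarrow\PP(\rho_0u_0)\ \hbox{ in }L^2
\end{equation}
as $n\to\infty$, uniformly in $t_*$ and $\zeta$.

The classical theory (see \cite{D04}) provides a unique maximal solution $(\rho,u)$ with $u$ continuous in time with values in $H^4$. It satisfies the energy balance, and it may be continued as long as $\nabla u$ remains bounded. On compact subintervals of its life span, it depends continuously on $\zeta$ in the uniform norm.

In the rest of the section, the integrals in \eqref{MB} start from $t_*$, the pulses with $k\le n$ are evaluated at time $t-t_*$, and the pulses with $k>n$ are replaced by zero. Since $N_n^2t_*\le1$, the bounds of Section \ref{s:data} are unchanged. We set
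$$V:=\sum_kV_k,\qquad\xi(t):=\int_{t_*}^tV(0,s)\,ds,\qquad\wt U(x,t):=U(x-\xi(t),t),\qquad d:=u-V-\wt U .$$
We split $d=z+w$, where $z$ is defined by
\begin{equation}\label{z}
\partial_tz+\xi'\cdot\nabla z-\Delta z+\PP\div(\wt U\odot d)=0,\qquad z(t_*)=z_* ,
\end{equation}
and we put $v:=\wt U+z$. Thus $u=V+v+w$.

At the initial time, we have $\|v_*\|_{W^{m,p}}\lesssim t_*^{-\frac{1+m}2+\frac3{2p}}$ for $m\le2$, and
$$(\Id+\PP a_*)(u_*-v_*)=m_*-v_*-\PP(a_*v_*).$$
The right-hand side is bounded in $L^p$ independently of $t_*$, because $a_*$ vanishes near the origin. By interpolation, $\|w(t_*)\|_\infty\le C_nt_*^{-3/p}$. So we may take $t_*$ so small that, for all $\zeta$ as above,
\begin{equation}\label{init}
\|u_*\|_{W^{m,p}}\le t_*^{-\frac{1+m}2}\ \hbox{ for }\ m\le2\andf\|w(t_*)\|_\infty\le t_*^{2\eta-\frac12}.
\end{equation}

\begin{prop}\label{p:key}
There exists $T>0$, independent of $n$, $t_*$ and $\zeta$, with the following property. Assume that the solution exists on $[t_*,T']$ for some $T'\le T$, and that
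\begin{equation}\label{H}
\|d(t)\|_\infty\le t^{\eta-\frac12}\quad\hbox{on }\ [t_*,T'].
\end{equation}
Then $\|w(t)\|_\infty\le t^{\frac{3\eta}2-\frac12}$ on $[t_*,T']$.
\end{prop}

\subsection{Proof of Proposition \ref{p:key}}

All constants are independent of $n,t_*,\zeta$ and $T'$, and $T$ is as small as needed. We write $A\lessapprox B$ for $A\le C|\log t|^CB$. Let $I_t:=[\max(t_*,t/2),t]$, and let $[f]_t$ be the best constant in
$$|f(x,s)-f(x',s')|\le[f]_t\Bigl(\frac{|x-x'|+|s-s'|^{1/2}}{\sqrt t}\Bigr)^{\frac12},\qquad s,s'\in I_t .$$

\subsubsection*{Step 1. Rough bounds}

Summing \eqref{V} over $k$ and using \eqref{H}, we get
\begin{equation}\label{sup}
\|V(t)\|_\infty+\|u(t)\|_\infty\lesssim t^{-\frac12}|\log t|^{\frac12}.
\end{equation}
Hence the flow $\Phi_t$ of $u$ issued from time $t_*$ satisfies
\begin{equation}\label{disp}
|\Phi_t(x)-x|+|\xi(t)|\le\sqrt t\,|\log t| .
\end{equation}
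Write Duhamel's formula for \eqref{z} in the frame moving with $\xi$. From \eqref{conv} and the H\"older smoothing of the heat flow, we obtain
$$|z(x,t)|\lesssim t^\eta(\sqrt t+|x-\xi(t)|)^{-1}\andf[z]_t\lessapprox t^{-\frac12}.$$
The same H\"older bound holds for $V$ and $\wt U$. By the energy balance, $u$ is bounded in $L^2$. Thus
\begin{equation}\label{L4}
u,\ \wt U,\ v,\ d,\ w\ \hbox{ and }\ \sum_k|V_k|\quad\hbox{are }\lessapprox t^{-\frac12}\ \hbox{ in }L^4\cap L^\infty .
\end{equation}

The field $\hat u:=t^2u$ solves the Stokes system with source $-a\partial_t\hat u+2t\rho u-\rho u\cdot\nabla\hat u$. We apply $L^p$ maximal regularity on $(t_*,t)$. The first term is absorbed because $a$ is small. For the last one, we use $\|\nabla\hat u\|_p^2\lesssim\|\hat u\|_p\|\nabla^2\hat u\|_p$ and Young's inequality. In view of \eqref{init} and \eqref{L4}, this gives
\begin{equation}\label{W2p}
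\|(\partial_t\hat u,\nabla^2\hat u)\|_{L^p(\R^3\times(t_*,t))}\lessapprox t^{\frac12+\frac1p}.
\end{equation}
We now rescale and apply the parabolic Sobolev embedding. When $I_t$ is short, its constant is controlled thanks to \eqref{init}. We get
\begin{equation}\label{holder}
[u]_t+[d]_t+[w]_t+\sqrt t\,[\nabla u]_t\lessapprox t^{-\frac12-\frac3{2p}}.
\end{equation}
Interpolating between \eqref{H} and the resulting $C^{3/2}$ bound on $d(t)$ yields
\begin{equation}\label{lip}
\|\nabla d(t)\|_\infty\lesssim t^{\frac\eta4-1}.
\end{equation}

\subsubsection*{Step 2. The fine layers remain oscillatory}

Let $T_k:=(N_kN_{k-1})^{-1}$. In what follows, $k=k(t)$ is the integer such that $T_{k+1}<t\le T_k$. We have
\begin{equation}\label{window}
N_{k-1}\le t^{-\frac12+\frac1{500}},\qquad N_{k+1}\ge t^{-\frac12-\frac1{500}}\andf N_k^{-\frac1{200}}\le t^{\frac1{500}}.
\end{equation}
Write $a=\sum_ja_j+a'$, where $a_j$ is the transport of $a_j^0$ by the flow (and is zero for $j>n$). Let $a_{>k}:=\sum_{j>k}a_j$ and $J_t:=e^{t^{1+2\kappa}\Delta}$. We claim that
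\begin{equation}\label{weak}
\|J_t(a_{>k}f)(t)\|_\infty\lesssim t^{\frac\kappa2}\bigl(\|f(t)\|_\infty+[f]_t\bigr).
\end{equation}
As $J_t$ averages at scale $t^{\frac12+\kappa}$, it suffices to show that $\|J_ta_{>k}(t)\|_\infty\lesssim t^\kappa$.

Let $R:=t^{\frac12+2\kappa}$ and $t_0:=t^{1+6\kappa}$, and consider a trajectory issued from a point $x$ with $|x|\ge R$. By \eqref{disp}, it stays at distance at least $R/2$ from $0$ and from $\xi$ until time $t_0$. Let us integrate $|\nabla u|$ along it up to time $t$.
\begin{itemize}
\item By \eqref{lip}, $\nabla d$ contributes $O(1)$.
\item The term $\nabla\wt U$ contributes at most $C+C_U\log(t/t_0)$.
\item By \eqref{V}, the pulses with $j\le k+8$ contribute $O(K_k)=o(|\log t|)$.
\item If $j\ge k+9$, then $A_j\subset B(0,R/4)$ and $N_j^2t_0\ge(N_j/N_{k+1})^2\ge N_j^{1/10}$. Hence $\nabla V_j$ contributes $O(N_j^{-1/200})$.
\end{itemize}
Consequently, $|\nabla\Phi_t(x)|\lesssim t^{-(6C_U+1)\kappa}$ for $|x|\ge R$.

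Let $G$ be any translate of the kernel of $J_t$. Since $\Phi_t$ preserves the measure,
$$\int a_{>k}(t)\,G\,dx=\sum_{k<j\le n}\int\delta_j\chi_j\cos(N_jx_j)\,G\circ\Phi_t\,dx .$$
Insert a smooth cut-off between the radii $R$ and $2R$. The inner part is $O(R^3\|G\|_\infty)=O(t^{3\kappa})$. After one integration by parts, the outer part is bounded by
$$CN_{k+1}^{-1}\bigl(R^{-1}+t^{-(6C_U+1)\kappa}\|\nabla G\|_1\bigr)\lesssim t^{\frac1{500}-(6C_U+2)\kappa}=t^\kappa .$$
This proves \eqref{weak}.

\subsubsection*{Step 3. The equation for $w$}

By \eqref{NS} and \eqref{z},
$$v=e^{(t-t_*)\Delta}v_*-\cB(\xi'\odot v+\wt U\otimes\wt U+\wt U\odot d).$$
We subtract this identity and all the identities \eqref{pulse} from \eqref{mild}. Set
$$\varrho_k:=\sum_{j\in\cI_k}a_j-\wt a_k,\qquad a^\circ:=a-\sum_{j\in\cI_k}a_j\andf V':=V-V_k .$$
Taking $k=k(s)$ at each time $s$ in the source terms, we find
\begin{equation}\label{w}
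w=w_0-\cM(aw+\varrho_kV_k+Z)-\cB(\rho V_k\odot w+\varrho_kV_k\otimes V_k+F),
\end{equation}
where
\begin{align*}
w_0:={}&e^{(t-t_*)\Delta}\Bigl(\sum_{j\le n}\PP\nu_j-U_{\rm out}\Bigr)-(\Id-\PP)\sum_jZ_j',\\
Z:={}&av+a^\circ V_k+aV'-\sum_{j\ne k}\wt a_jV_j-\sum_jZ_j,\\
F:={}&a\bigl(V\odot v+\wt U\otimes\wt U+\wt U\odot d\bigr)+a^\circ V_k\otimes V_k+\rho\,d\otimes d+(V-\xi')\odot v\\
&+\rho\bigl(V'\otimes V'+V'\odot(V_k+w)\bigr)-\sum_{j\ne k}(1+\wt a_j)V_j\otimes V_j-\sum_jF_j .
\end{align*}
We claim that
\begin{equation}\label{ZF}
\sqrt t\,\|J_tZ(t)\|_\infty+t\,\|J_tF(t)\|_\infty\lesssim t^{2\eta}.
\end{equation}
For $\rho\,d\otimes d$, this is \eqref{H}. In the terms containing $a^\circ V_k$, $av$ or $a\wt U$, the contribution of $a_{>k}$ is handled by \eqref{weak} and \eqref{holder}, since $\frac\kappa2-\frac3{2p}>2\eta$. Everything else gains a factor $t^{1/500}$ pointwise, up to logarithms, for the following reasons.
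\begin{itemize}
\item By \eqref{V}, \eqref{window} and Proposition \ref{p:pulse},
$$\sum_{j\ne k}|V_j|+\sum_j\bigl(|Z_j|+|Z_j'|+\sqrt t\,|F_j|\bigr)\lessapprox t^{-\frac12+\frac1{500}}.$$
\item By \eqref{Vflat}, we have $|V-\xi'|\lesssim t^{-1+\frac1{400}}|x|$, while $|x||v|\lessapprox1$.
\item By \eqref{disp}, we have $|v|+|\wt U|\lesssim N_{k-1}$ on the supports of the $a_j(t)$ with $j\le k$.
\item On the supports of the $a_j(t)$ with $j\le k-8$, we have $\omega_k\lesssim N_{k-9}/N_{k-8}\lesssim t^{\frac1{500}}$.
\item Since $|a'(x,t_*)|\lesssim|x|^{\frac1{10}}$, we have $|a'(x,t)|\lesssim(|x|+\sqrt t|\log t|)^{\frac1{10}}$. Hence $|a'|(|v|+|\wt U|+|V_k|)\lesssim t^{-\frac12+\frac1{500}}$.
\end{itemize}

By \eqref{L4} and Proposition \ref{p:pulse}, $\sqrt tZ$ and $tF$ are $\lessapprox1$ in $L^4$. So \eqref{ZF} also holds in $L^p$, with $t^{1.9\eta}$ instead of $t^{2\eta}$. Now, for $s\le t$ we have $\|J_tf\|_p\le\|J_sf\|_p$, and the norm of $\Delta e^{(t-s)\Delta}J_t$ on $L^p$ is $O((t-s+t^{1+2\kappa})^{-1})$. Therefore
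$$\|J_t^2\cM Z(t)\|_p+\|J_t^2\cB F(t)\|_p\lesssim t^{1.8\eta-\frac12}.$$
The same bound holds for $(\Id-J_t^2)w(t)$, by \eqref{holder} and \eqref{L4}. It also holds for $w_0(t)$. Indeed, $U_{\rm out}\in L^p$, the $Z_j'$ have been bounded above, and \eqref{nu} together with $t_*\le N_n^{-6}$ gives
$$\sum_{j\le n}\|e^{(t-t_*)\Delta}\nu_j\|_p\lesssim\sum_{j\le n}\Bigl(\min\bigl(N_j^2,N_j^{-1}(t-t_*)^{-\frac12}\bigr)+|\Omega_j|^{\frac1p}\Bigr)\lesssim t^{-\frac13}.$$
Applying $J_t^2$ to \eqref{w}, we conclude that
\begin{equation}\label{wp}
\|w(t)\|_p\le\|\cM(aw+\varrho_kV_k)(t)\|_p+\|\cB(\rho V_k\odot w+\varrho_kV_k\otimes V_k)(t)\|_p+Ct^{1.8\eta-\frac12}.
\end{equation}

\subsubsection*{Step 4. Absorbing the linear terms}

For fixed $k\le n$, the function $\varrho_k$ vanishes at time $t_*$ and satisfies
$$(\partial_t+u\cdot\nabla)\varrho_k=-(\partial_t+V_k\cdot\nabla)\wt a_k-(V-V_k+v+w)\cdot\nabla\wt a_k .$$
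For $t\le T_k$, we have $|v|\lesssim N_{k-1}$ on $\Omega_k$, and $\int_{t_*}^t\|V-V_k\|_\infty\,ds\lesssim\Lambda_k(N_{k+1}^{-1}+tN_{k-1})$. Hence \eqref{at} and \eqref{param} give
$$\|\varrho_k(t)\|_p\lesssim N_k\int_{t_*}^t\|w\|_p\,ds+N_k^{-\frac1{200}}(1+N_k^2t).$$
Extend all functions by zero for $t<t_*$, and define
$$\cK_kf(t):=K_kN_k\int_0^t\frac{e^{-N_k^2s/2}}{\sqrt{t-s}}f(s)\,ds\andf\cK:=\sum_{k\ge k(T)}\cK_k .$$
Using \eqref{V} and $N_ke^{-N_k^2(t-s)/2}\lesssim(t-s)^{-1/2}$, we get, again with $k$ depending on time,
\begin{equation}\label{lin}
\begin{gathered}
\|\varrho_kV_k\|_p\lesssim\cK\|w\|_p+t^{2\eta-\frac12},\\
\|\cB(\rho V_k\odot w+\varrho_kV_k\otimes V_k)\|_p\lesssim\cK\bigl(\|w\|_p+\|\varrho_kV_k\|_p\bigr).
\end{gathered}
\end{equation}
The next lemma, proved in the Appendix, is where the condition $K_k^2\ll\log N_k$ is used.

\begin{lemma}\label{l:weight}
There exists a nonincreasing function $\Gamma\ge0$, with $\Gamma(t)=o(|\log t|)$ as $t\to0$, such that the following holds for the norm $\|f\|_*:=\|t^\beta e^\Gamma f\|_{L^p(0,T')}$. The operator $\cK_k$ has norm $O(\Lambda_k^{-\theta/4})$. The operator $\cM$, acting on $L^p(\R^3)$-valued functions, is bounded by a constant depending only on $p$ and $\beta$.
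\end{lemma}

The norm of $\cK$ thus tends to $0$ with $T$, and $\|t^{1.8\eta-1/2}\|_*\lesssim1$. As $a$ is small, all the terms containing $w$ in the right-hand sides of \eqref{wp} and \eqref{lin} can be absorbed. This gives $\|w\|_*\lesssim1$, and in particular
\begin{equation}\label{wLp}
\|w\|_{L^p(\R^3\times I_t)}\lesssim t^{1.7\eta-\frac12}.
\end{equation}

\subsubsection*{Step 5. Conclusion}

Assume that $|w(x,t)|>t^{\frac{3\eta}2-\frac12}$ at some point. By \eqref{holder}, $|w|$ exceeds half of this value on the backward parabolic cylinder of radius $t^{\frac12+4\eta}$ with top center $(x,t)$. By \eqref{init}, that cylinder does not reach the time $t_*$. Hence the left-hand side of \eqref{wLp} is $\gtrsim t^{\frac{3\eta}2-\frac12+\frac5p}=t^{1.55\eta-\frac12}$. This is impossible if $T$ is small enough.\qed

\section{The proof of non-uniqueness}\label{s:proof}

We first choose $\zeta$ so as to prescribe the unstable component of the regularized solution at time $T$. We then let $n$ tend to infinity. In the limit, $\zeta$ disappears from the data but that component is preserved.
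\medbreak
Let $s_i:=2^{-i}T$. We take $t_*=s_I$, with $I$ large in terms of $n$. As long as the solution exists, we set
$$\zeta_i:=s_i^{\frac12-\eta}z\bigl(\xi(s_i)+\sqrt{s_i}\,\cdot,s_i\bigr)\in X,\qquad0\le i\le I,$$
so that $\zeta_I=\zeta$. In the frame moving with $\xi$, Equation \eqref{z} is \eqref{LNS} with the source $-\PP\div(U\odot w)$. As long as \eqref{H} holds, Proposition \ref{p:key} and \eqref{conv} thus give, for $s_i\le t\le s_{i-1}$,
$$t^{\frac12-\eta}\|d(t)\|_\infty\le C\bigl(\|\zeta_i\|_X+T^{\frac\eta2}\bigr).$$
Fix $c_0\in(0,1)$ such that $Cc_0\le1/4$, and take $T^{\eta/2}\le c_0$. The right-hand side is then at most $1/2$ whenever $\|\zeta_i\|_X\le c_0$. Also, \eqref{H} prevents blow-up, owing to \eqref{lip}.

By a continuity argument starting from \eqref{init}, we get the following for $1\le i\le I$. If $\|\zeta_j\|_X<c_0$ for $i\le j\le I$, then the solution exists and satisfies \eqref{H} up to time $s_{i-1}$, and
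\begin{equation}\label{rec}
\zeta_{i-1}=\cS\zeta_i+R_i(\zeta)\with\|R_i(\zeta)\|_X\lesssim T^{\frac\eta2}.
\end{equation}
By induction, this condition defines an open subset of $X_u$ on which $R_i$ is continuous, and the subset where $\|\zeta_j\|_X\le c_0/2$ for $i\le j\le I$ is compact.

Let $\Theta:\R_+\to[0,1]$ be continuous, equal to $1$ on $[0,c_0/4]$ and to $0$ on $[c_0/2,\infty)$. Then
$$\wt R_i(\zeta):=R_i(\zeta)\prod_{j=i}^I\Theta(\|\zeta_j\|_X),$$
extended by zero, is continuous and bounded on all of $X_u$. Define $\wt\zeta_I:=\zeta$ and $\wt\zeta_{i-1}:=\cS\wt\zeta_i+\wt R_i(\zeta)$. The map $\zeta\mapsto\Pi\wt\zeta_0$ is a bounded continuous perturbation of the automorphism $\cS^I$ of $X_u$. By Brouwer's theorem, it is onto.

Given $\zeta^\circ\in X_u$, choose $\zeta$ such that $\Pi\wt\zeta_0=\zeta^\circ$. Since $\cS$ has no spectrum on the unit circle, we may estimate $\Pi\wt\zeta_i$ starting from $i=0$, and $(\Id-\Pi)\wt\zeta_i$ starting from $i=I$, where it vanishes. This gives
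$$\max_i\|\wt\zeta_i\|_X\le C\bigl(\|\zeta^\circ\|_X+T^{\frac\eta2}\bigr)$$
with $C$ independent of $I$. We fix $T$, and a ball $B$ of $X_u$ centered at $0$, so that the right-hand side is at most $c_0/4$ for $\zeta^\circ\in B$. A downward induction on $i$ then shows that all the factors $\Theta$ equal $1$ and that $\wt\zeta_i=\zeta_i$.

Thus, for every $\zeta^\circ\in B$ and every $n$, we have a solution $(\rho^n,u^n)$ on $[t_*^n,T]$ that satisfies \eqref{H} and $\Pi\zeta_0^n=\zeta^\circ$.
\medbreak
We now let $n\to\infty$. By \eqref{sup}, \eqref{W2p} and \eqref{holder}, a subsequence of $(u^n)$ converges locally uniformly on $\R^3\times(0,T]$ to some $u$ with the regularity stated in Theorem \ref{main}. By the mass equation, we may also assume that $\rho^n(t)$ converges weakly $*$ to some $\rho(t)$ for all $t\in(0,T]$.

The initial densities converge uniformly to $\rho_0$. By \eqref{mconv}, the initial velocities converge to $u_0$ in $L^2$. The energy is bounded, so times close to $0$ contribute uniformly little to the weak formulation. Hence $(\rho,u)$ solves \eqref{INS} on $[0,T]$ with data $(\rho_0,u_0)$. By lower semicontinuity, it satisfies the energy inequality for all $t\le T$. We extend it beyond $T$ by applying Lions' existence theorem \cite[Chap.~2]{Lions} to $(\rho(T),u(T))$.
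\medbreak
It remains to show that $u$ determines $\zeta^\circ$. The fields $V^n$ and the paths $\xi^n$ converge, locally uniformly for $t>0$, to limits that do not depend on $\zeta^\circ$. So $d^n$ converges to a field $d$ that is determined by $u$.

Write Duhamel's formula for \eqref{z} in the moving frame. The contribution of $z_*$ tends to $0$. By \eqref{H}, \eqref{conv} and dominated convergence, the bounded sequence $(\zeta_0^n)$ converges pointwise to
$$\zeta_0:=-T^{\frac12-\eta}\Bigl(\int_0^Te^{(T-s)\Delta}\PP\div\bigl(U(\cdot,s)\odot d(\cdot+\xi(s),s)\bigr)\,ds\Bigr)(\sqrt T\,\cdot).$$
Lemma \ref{l:spec} gives $\zeta^\circ=\Pi\zeta_0$. Distinct points of $B$ therefore yield solutions that are distinct on $(0,T]$. Since $X_u\ne\{0\}$, this proves item (iii). Items (i) and (ii) were proved in Proposition \ref{p:data}.\qed

\section{Appendix}

We first establish the properties of the norms $|\cdot|_0$ and $|\cdot|_1$.

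\begin{proof}[Proof of Lemma \ref{l:leray}]
Integrating along rays from infinity gives
$$|f(x)|\lesssim|f|_1\int_{|x|}^\infty\frac{\omega_k(s)}{r(s)}\,ds\lesssim\Lambda\,\omega_k(x)|f|_1,$$
whence $|f|_0\lesssim\Lambda|f|_1$. The bounds on $\chi_jf$ follow from this and Leibniz' formula, since $r\nabla\chi_j$ and its rescaled derivatives are $O(\Lambda^{-1})$.

To estimate $\PP\nabla f$ on $B(x,r(x)/2)$, we split $\nabla f$ by means of a smooth cut-off that equals $1$ on $B(x,2r(x)/3)$ and is supported in $B(x,3r(x)/4)$. For the inner part, we use the continuity of $\PP$ on $H^{10}$. For the outer part, we use the decay of the kernel of $\PP$ and of its derivatives, and the inequality
$$\int_{\R^3}\frac1{(r(x)+|x-y|)^3}\,\frac{\omega_k(y)}{r(y)}\,dy\lesssim\frac{\omega_k(x)}{r(x)}\cdotp$$
It holds because $r(y)\omega_k(y)\lesssim r(x)\omega_k(x)$ for $|y|\le2r(x)$, and $\omega_k(y)\le\omega_k(x)$ otherwise. This proves $|\PP f|_1\lesssim|f|_1$.

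In \eqref{log}, both terms are bounded in the norm $|\cdot|_1$. So it suffices to bound their difference pointwise by $C\omega_k$. Away from the origin, the kernel of $\PP$ is
$$\mathsf k(y)=\frac{3y\otimes y-|y|^2\Id}{4\pi|y|^5}\cdotp$$
If $|x|\ge2/N_{k-8}$, the bound follows from the decay of $\mathsf k$. Otherwise, the region $|y|\le2|x|$ contributes $O(1)$ to $\PP(g\psi e)(x)$. In the region $|y|\ge2|x|$, we have $\mathsf k(x-y)=\mathsf k(y)+O(|x||y|^{-4})$. Integrating $\mathsf k(y)g\psi e$ over that region in polar coordinates gives the main term, up to $O(1)$.
\end{proof}

Next, we turn to the spectrum of the linearized flow.

\begin{proof}[Proof of Lemma \ref{l:spec}]
By \eqref{conv} with $m=1$, the Picard series for \eqref{LNS} converges in $X$, uniformly on $[1,2]$. So $S$ is bounded on $X$. By dominated convergence, it preserves bounded pointwise convergence.

Let $S_0$ be the operator corresponding to the heat equation, so that
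$$S_0^jf=2^{j/2}\bigl(e^{(2^j-1)\Delta}f\bigr)(2^{j/2}\,\cdot).$$
Its powers are uniformly bounded on $X$ and on $L^2$. By \eqref{conv} with $m=2$, the operator $S-S_0$ maps the unit ball of $X$ to a set of uniformly H\"older continuous functions bounded by $C(1+|x|)^{-2}$. Hence it is compact on $X$, and bounded from $X$ to $L^2$. The spectrum of $S$ outside the closed unit disc thus consists of isolated eigenvalues of finite multiplicity.

The function $\phi$ of Theorem A is bounded, by parabolic regularity. The associated solution of \eqref{LNS} tends to $0$ in $L^2$ as $t\to0$. Writing Duhamel's formula from $t=0$ and using \eqref{conv}, we see that $\phi\in X$. Moreover $S\phi=2^\lambda\phi$. We take $\eta\in(0,\min(\lambda,\kappa/5))$ such that $S$ has no eigenvalue of modulus $2^\eta$. Then $X_u$ is finite dimensional and contains $\phi$.

Let $S_u$ be the restriction of $S$ to $X_u$. Its negative powers decay exponentially, so we have the telescopic identities
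$$f=\sum_{j\ge0}S_0^j(S-S_0)S_u^{-j-1}f\ \hbox{ for }f\in X_u,\andf\Pi=\sum_{j\ge0}S_u^{-j-1}\Pi(S-S_0)S_0^j .$$
The first one shows that $X_u\subset L^2$. As $S$ maps $L^2$ to every $H^m$ and $X_u=SX_u$, we get $X_u\subset H^m$. The second one gives the last assertion, because the compact operator $S-S_0$ turns bounded pointwise convergence into convergence in $X$.
\end{proof}

Finally, we construct the time weight.

\begin{proof}[Proof of Lemma \ref{l:weight}]
Set
$$L_k:=\Lambda_k^{1-\frac\theta2},\qquad t_k:=4N_k^{-2}\log\Lambda_k\andf\Gamma(t):=\sum_{k\ge k_0}L_kN_k^2(2t_k-t)_+ .$$
The $k$-th term is at most $8L_k\log\Lambda_k$, and it vanishes unless $\Lambda_k\lesssim|\log t|$. Hence $\Gamma(t)=o(|\log t|)$.

Since $0\le\beta<1-1/p$, the operator $\cM$ is bounded on $L^p(0,\tau;L^p)$ with the weight $t^\beta$, uniformly in $\tau$. This is maximal regularity with power weights, see \cite{PS}. On $(0,T')$, the nonincreasing function $e^{p\Gamma}$ is a superposition of indicator functions of intervals $(0,\tau)$. So $\cM$ is bounded for $\|\cdot\|_*$, with the same constant.

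Let $H(t,s):=(t-s)^{-\frac12}s^{-\frac12}(t/s)^\beta$ for $0<s<t$. This kernel is homogeneous of degree $-1$ and $\beta+1/p<1/2$, so it defines a bounded operator on $L^p(\R_+)$. We drop the index $k$ from $K,N,L,\Lambda$. After conjugation by the weight, the kernel of $\cK_k$ is
$$KN\sqrt s\,e^{-N^2s/2}\,e^{\Gamma(t)-\Gamma(s)}H(t,s).$$
If $s\ge t_k$, it is $O(K\Lambda^{-1}H)$. If $s\le t_k$, then $\Gamma(s)-\Gamma(t)\ge LN^2\min(s,t-s)$, and there are two cases. For $t\ge2s$, the kernel is $O(KL^{-1/2}H)$. For $t\le2s$, it is bounded by the convolution kernel $CKN(t-s)^{-1/2}e^{-LN^2(t-s)}$, whose integral is $O(KL^{-1/2})$. Since $K\Lambda^{-1}\le KL^{-1/2}=\Lambda^{-\theta/4}$, the lemma follows.
\end{proof}

\end{document}
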